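\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{ass}{Assumption}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{A geodesic path-following method for moment polytopes\\ and the quantum marginal problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Membership in a moment polytope is a noncommutative generalization of linear programming. It includes the one-body quantum marginal problem, which is a main target of geodesic interior-point methods and for which known guarantees are exponential in the input length. We give a deterministic algorithm that decides the marginal problem exactly, in time polynomial in the input length and in the reciprocal of the smallest gap between prescribed eigenvalues. The input may lie on the boundary of the polytope or arbitrarily close to it. The algorithm applies to every representation of a product of general linear groups. It follows a penalty path along great circles of the unit sphere and, unlike scaling algorithms, does not stay in one group orbit. We show that each iteration either makes progress that is independent of the size of the objective or exhibits an exact inequality for the polytope. The case of repeated eigenvalues remains open.
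\end{abstract}

\section*{Introduction}
Let $\fg$ denote the complex $n\times n$ matrices that are block diagonal with fixed block sizes, and let $G$ denote the invertible ones. Let $G$ act on $\C^N$ by a rational representation, written $U\cdot\psi$, with derivative $\pi:\fg\to\C^{N\times N}$. We choose coordinates in which $\pi(Z^*)=\pi(Z)^*$ and $\pi(\diag x)$ is diagonal. Its diagonal entries are $\ip{x}{\omega_a}$ for \emph{weights} $\omega_1,\dots,\omega_N\in\mathbb{Z}^n$. We fix an integer $L\ge1$ with $\|\pi(Z)u\|\le L\|Z\|\|u\|$, where $\|\cdot\|$ is the Euclidean or Frobenius norm. The \emph{moment} of a unit vector $\psi$ is the Hermitian matrix $\mu(\psi)\in\fg$ defined by
\[
\tr(\mu(\psi)Z)=\ip{\psi}{\pi(Z)\psi}\qquad\text{for all }Z\in\fg .
\]
Write $\lambda(M)\in\R^n$ for the eigenvalues of a Hermitian $M\in\fg$, sorted in nonincreasing order within each block. By a theorem of Mumford and Kirwan~\cite{ness,kirwanIII}, the set
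\[
\Delta:=\{\lambda(\mu(\psi)):\|\psi\|=1\}
\]
is a convex polytope with rational vertices, called the \emph{moment polytope}. Given $p\in\R^n$, we want to know which of the following two systems is solvable:
\begin{equation}\label{eq:main}
\lambda(\mu(\psi))=p,\ \ \|\psi\|=1
\qquad\qquad\text{or}\qquad\qquad
\ip{x}{q-p}>0\ \text{ for all }q\in\Delta .
\end{equation}

If all blocks have size one, then $\Delta$ is the convex hull of the weights and \eqref{eq:main} is a primal-dual pair of linear feasibility problems. If $G$ acts factorwise on $\C^{n_1}\otimes\C^{n_2}\otimes\C^{n_3}$, then we can take $L=2$, and the blocks of $\mu(\psi)$ are the three marginals of the pure state $\psi$. In this case \eqref{eq:main} is the \emph{one-body quantum marginal problem}~\cite{klyachko} and $\Delta$ is the \emph{Kronecker polytope}. Exterior powers give the corresponding problem for fermions~\cite{ak}.

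Our running times depend on the separation of the prescribed eigenvalues.
\begin{ass}\label{ass:gap}
For a given $g\in(0,1]$, we have $p_i-p_{i+1}\ge g$ whenever $i$ and $i+1$ lie in the same block.
\end{ass}
\noindent This condition can be read off the input. It says nothing about the distance from $p$ to the nontrivial facets of $\Delta$, which may be zero or exponentially small. We also assume $\|p\|\le L$, since otherwise $p$ is not even in the convex hull of the weights.

\paragraph{Geodesic interior-point methods}
Permenter~\cite{permenter} showed that the central path of a symmetric-cone program can be tracked with geodesic updates, which for linear programs are additions in the log domain. Hirai, Nieuwboer and Walter~\cite{hnw} then built interior-point methods for objectives that are only geodesically convex. They name the quantum marginal problem as a motivating application and record that no polynomial-time algorithm is known for it. The problem lies in $\mathsf{NP}\cap\mathsf{coNP}$~\cite{bcmw}, and the analogous problems for sums of Hermitian matrices and for quivers lie in $\mathsf{P}$~\cite{kt,vwquiver}.

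The known approach to \eqref{eq:main} picks a random vector and minimizes a geodesically convex function over its $G$-orbit, a problem posed on a product of positive definite cones. First-order methods reach accuracy $\epsilon$ in time polynomial in $1/\epsilon$~\cite{bfgoww18,bfgoww19}; see~\cite{dsw} for recent developments. An exact answer, however, requires an exponentially small $\epsilon$. Second-order and interior-point methods~\cite{bfgoww19,hnw}, and a recent ellipsoid method for symmetric spaces~\cite{ellsym}, depend on $\log(1/\epsilon)$, but they pay for the distance to an approximate minimizer. This distance can be exponential for tensors~\cite{fr}. The cost cannot be avoided by black-box methods~\cite{cb}, and negative curvature also obstructs good barriers~\cite{cnw}.

\paragraph{Path following on the sphere}
We prove that \eqref{eq:main} can be decided exactly and deterministically in time polynomial in the input length, $L$ and $1/g$ (Theorem~\ref{thm:exact}). In particular, the quantum marginal problem is in $\mathsf{P}$ for spectra with inverse-polynomial gaps. To our knowledge, no bound polynomial in the dimensions and in $\log(1/\epsilon)$ was previously known for three-party states, with or without Assumption~\ref{ass:gap}.

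The polytope $\Delta$ belongs to the whole representation, so nothing forces an algorithm to stay in one orbit. We move $\psi$ along great circles of the unit sphere, and we accept that the resulting problem is not convex. For a candidate separator $x$, we approximately minimize
\[
t\ip{x}{q-p}+\tfrac12\|q-p\|^2,\qquad q=\lambda(\mu(\psi)),
\]
while repeatedly doubling $t$. The quadratic term keeps $q$ near $p$, and hence keeps its entries separated. The main point is that each doubling costs polynomially many iterations, \emph{however large $t$ has become}. An outer ellipsoid method chooses $x$.

\paragraph{Log-domain interpretation}
Our basic update multiplies each coordinate of $\psi$ by a factor close to one that depends on its reduced cost. For linear programs it is therefore a log-domain step. The reduced costs can be exponentially large, and we clip them. Clipping is what takes the iterate out of its orbit.

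\paragraph{Relationship with the inequalities of Ressayre}
When no update makes progress, a certain tangent map is surjective, and this proves an inequality for $\Delta$. Such certificates are due to Ressayre~\cite{ressayre} and Vergne and Walter~\cite{vw}, and they underlie the $\mathsf{coNP}$ bound of~\cite{bcmw}. The form we use goes back to Franz~\cite{franz}. The absence of spurious local minima is a principle from Kirwan's Morse theory of moment maps~\cite{kirwan}. Scaling coordinates individually and following directions of negative curvature are borrowed from interior-point methods~\cite{dikin,ye}. Our contribution is a descent estimate that is uniform in the objective, and with it a way to \emph{find} a certificate in polynomial time.

\paragraph{Outline}
Section~\ref{sec:updates} defines certificates and updates. Section~\ref{sec:alg} states the algorithm and bounds its number of iterations using two lemmas, which are proved in Section~\ref{sec:descent}. Section~\ref{sec:exact} treats finite precision, exact membership, linear optimization and Kronecker coefficients. It ends with the cases that we do not resolve.

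\section{Certificates and geodesic updates}\label{sec:updates}
Throughout, a pair of indices $(i,j)$ lies in a common block. We write $e_i$ for the standard basis vectors of $\C^n$, $e_{ij}$ for the matrix units, and $\fn\subseteq\fg$ for the strictly lower triangular matrices. Inner products are conjugate-linear in the first argument. For $y\in\R^n$ and $E\in\fg$, we abbreviate $\ip{y}{E}:=\sum_iy_iE_{ii}$. We use the following standard facts, the last of which is the Hoffman--Wielandt inequality~\cite{bhatia}.

\begin{lem}\label{lem:facts}
The following statements hold.
\begin{enumerate}[label=(\alph*),nosep]
\item $\|\omega_a\|\le L$ for all $a$, and $\|\mu(\psi)\|\le L$ for all unit vectors $\psi$.
\item $\pi(e_{ij})$ maps vectors of weight $\omega$ to vectors of weight $\omega+e_i-e_j$.
\item $\mu(Q\cdot\psi)=Q\mu(\psi)Q^*$ for every unitary $Q\in G$.
\item $\|\lambda(M)-\lambda(M')\|\le\|M-M'\|$ for all Hermitian $M,M'\in\fg$.
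\end{enumerate}
\end{lem}
\noindent We call $(\psi,q)$ \emph{aligned} if $\|\psi\|=1$, $\mu(\psi)=\diag q$ and $q=\lambda(\mu(\psi))$. By (c), any unit vector can be aligned by a unitary element of $G$. We denote this operation by {\tt align}.

\subsection{Certificates}
For $S\subseteq\{1,\dots,N\}$, let $V_S\subseteq\C^N$ denote the vectors supported on $S$, and let $P_S:=\conv\{\omega_a:a\in S\}$.
\begin{defn}
The set $S$ is a \emph{certificate} if $V_S+\pi(\fn)v=\C^N$ for some $v\in V_S$.
\end{defn}
\noindent The next proposition is known~\cite{franz,ressayre,vw}. We prove it in our conventions, using the eigenvalue argument of Hersch and Zwahlen~\cite{hz}.

\begin{prop}\label{prop:cert}
If $S$ is a certificate, then $\Delta\subseteq P_S$.
\end{prop}
\begin{proof}
The polynomial map $(Z,v')\mapsto \exp(Z)\cdot v'$ from $\fn\times V_S$ to $\C^N$ has a surjective derivative at $(0,v)$. Its image therefore contains a nonempty Zariski-open set and is dense.

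Fix $x\in\R^n$ and an aligned pair $(\psi,q)$, and let $\beta:=\min_{a\in S}\ip{x}{\omega_a}$. It suffices to show $\ip{x}{q}\ge\beta$. Consider a unit vector $\psi'=U\cdot v'$ with $U\in\exp(\fn)$ and $v'\in V_S$. Orthonormalizing the columns of $U$ in order of decreasing $x_i$ gives $U=QR$, where $Q\in G$ is unitary and $R$ is triangular for this order. Thus $R_{ij}=0$ unless $x_i\ge x_j$. By Lemma~\ref{lem:facts}(b), the vector $R\cdot v'$ involves only weights with $\ip{x}{\omega_a}\ge\beta$. Hence
\begin{equation}\label{eq:cert1}
\tr(\mu(\psi')X)\ge\beta\qquad\text{for }X:=Q\diag(x)Q^*.
\end{equation}

We claim that $\ip{q}{X}\le\ip{x}{q}$, and we argue within one block. Let $I_s:=\{i:x_i>s\}$ and $F_s:=\spn\{e_i:i\in I_s\}$, and let $\Pi_s$ be the orthogonal projector onto $QF_s=UF_s$. Since $U$ is lower triangular, $UF_s$ meets $\spn\{e_i:i\ge m\}$ in a subspace of dimension at least $|\{i\in I_s:i\ge m\}|$. Therefore
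\[
\sum_{i\ge m}(\Pi_s)_{ii}\ \ge\ |\{i\in I_s:i\ge m\}|\qquad\text{for every }m,
\]
with equality when $m$ is the first index of the block. As $q$ is nonincreasing, summation by parts gives $\ip{q}{\Pi_s}\le\sum_{i\in I_s}q_i$. The claim follows on integrating, because $X=s_0\,\mathrm{Id}+\int_{s_0}^\infty\Pi_s\,ds$ for $s_0=\min_ix_i$.

Together with \eqref{eq:cert1}, the claim gives $\beta\le\ip{x}{q}+\|x\|\,\|\mu(\psi')-\mu(\psi)\|$. By density we may let $\psi'\to\psi$.
\end{proof}

\subsection{Update direction}
The algorithm uses the constants
\begin{equation}\label{eq:const}
\theta:=\frac{g^2}{64},\quad A:=3nL,\quad\Lambda:=\frac{4000\,nL}{g^2},\quad
\sigma:=\frac{\theta}{2^{16}\Lambda A^3},\quad\delta:=\frac{\sigma\theta^2}{32},\quad\gamma:=\frac{\sigma\delta^2}{4}.
\end{equation}
They satisfy $1/\gamma=O((nL)^{12}g^{-20})$, and we have not tried to optimize them. Given an aligned pair $(\psi,q)$ and a vector $y\in\R^n$, we define \emph{reduced costs} $b\in\R^N$, a \emph{local norm} on $\C^N$, and a \emph{clipped gradient} $\chi\in\C^N$ by
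\begin{equation}\label{eq:local}
b_a:=\ip{y}{\omega_a-q},\qquad
\|u\|_b^2:=\sum_a(1+|b_a|)|u_a|^2,\qquad
\chi_a:=\frac{b_a}{1+|b_a|}\,\psi_a .
\end{equation}

\begin{defn}[Update]\label{def:step}
Let $S:=\{a:b_a>-\theta\}$, and let $v$ be the orthogonal projection of $\psi$ onto $V_S$. The procedure {\tt step}$(\psi,q,y)$ distinguishes three cases.
\begin{enumerate}[label=(\roman*),nosep]
\item If $\|\chi\|_b>\delta$, it sets $\phi:=-\sigma\chi$.
\item Otherwise, if $V_S+\pi(\fn)v\ne\C^N$, it picks a vector $u$ orthogonal to this subspace with $\frac12\le\|u\|_b^2\le1$, and sets $\phi:=\sigma u$.
\item Otherwise, it halts the entire computation and outputs the certificate $S$.
\end{enumerate}
In the first two cases it returns {\tt align}$\big((\psi+\phi)/\|\psi+\phi\|\big)$.
\end{defn}
\noindent Before alignment, the new point lies on a great circle through $\psi$. Choosing it takes one kernel computation.

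\section{Path-following algorithm}\label{sec:alg}
For $x\in\R^n$, define the penalized objective
\[
\Phi_x(q):=\ip{x}{q-p}+\tfrac12\|q-p\|^2,
\]
whose gradient at $q$ is $x+q-p$. Figure~\ref{fig:alg} states the algorithm, which takes an accuracy $\epsilon\in(0,\frac12]$. The procedure {\tt decide} first brings $q$ near $p$. It then searches for a separator $x$ with the ellipsoid method. For each candidate, {\tt track} follows the minimizers of $\Phi_{tx}$ until it reaches a point of $\Delta$ that rules the candidate out.

\begin{figure}[t]
\small
\begin{minipage}[t]{.55\linewidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textbf{Procedure} {\tt decide}$(p,\epsilon)$\\
\>$(\psi,q)\leftarrow{\tt align}(\text{any unit vector})$\\
\>\textbf{while} $\Phi_0(q)>\theta$\\
\>\>$(\psi,q)\leftarrow{\tt step}(\psi,q,q-p)$\\
\>$\mathcal E\leftarrow$ unit ball of $\R^n$\\
\>\textbf{while} $\mathcal E$ has at least the volume of a ball of radius $\epsilon/L$\\
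\>\>$x\leftarrow$ center of $\mathcal E$\\
\>\>\textbf{if} $\|x\|>1$ \textbf{then} $c\leftarrow-x$\\
\>\>\textbf{else} $c\leftarrow{\tt track}(\psi,q,x)-p$\\
\>\>\textbf{if} $c=0$ \textbf{then accept}\\
\>\>$\mathcal E\leftarrow$ ellipsoid update for $\{x':\ip{c}{x'-x}\ge0\}$\\
\>\textbf{accept}
\end{tabbing}
\end{minipage}\hfill
\begin{minipage}[t]{.4\linewidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textbf{Procedure} {\tt track}$(\psi,q,x)$\\
\>$t\leftarrow\theta$\\
\>\textbf{while} $\ip{x}{q-p}>\epsilon$\\
\>\>\textbf{if} $\Phi_{tx}(q)\le\theta$\\
\>\>\>$t\leftarrow2t$\\
\>\>\textbf{else}\\
\>\>\>$(\psi,q)\leftarrow{\tt step}(\psi,q,tx+q-p)$\\
\>\textbf{return} $q$
\end{tabbing}
\end{minipage}
\caption{The membership algorithm (left) and its path-following subroutine (right). The subroutine works on a copy of $(\psi,q)$. Any call to {\tt step} may end the computation with a certificate.}\label{fig:alg}
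\end{figure}

The analysis rests on two lemmas, proved in Section~\ref{sec:descent}. The first guarantees a fixed decrease and places no bound on the size of $x$.

\begin{lem}[Descent]\label{lem:descent}
Let $(\psi,q)$ be aligned and let $x\in\R^n$. Suppose that $\Phi_x(q)>\theta$, and that $x=0$ or $\|q-p\|\le g/4$. Then {\tt step}$(\psi,q,x+q-p)$ either returns $(\psi_+,q_+)$ with $\Phi_x(q_+)\le\Phi_x(q)-\gamma$, or outputs a certificate $S$ with $p\notin P_S$.
\end{lem}
\noindent The second bounds the cost of following one path.

\begin{lem}[Tracking]\label{lem:track}
Let $(\psi,q)$ be aligned with $\Phi_0(q)\le\theta$, and let $\|x\|\le1$. Then {\tt track}$(\psi,q,x)$ makes at most $(2+\log_2\frac1\epsilon)(1+\theta/\gamma)$ calls to {\tt step}. It either returns a point $q'\in\Delta$ with $\ip{x}{q'-p}\le\epsilon$, or outputs a certificate $S$ with $p\notin P_S$.
\end{lem}

\begin{thm}[Main Result]\label{thm:main}
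Under Assumption~\ref{ass:gap}, the following statements hold for {\tt decide}$(p,\epsilon)$.
\begin{enumerate}[label=(\alph*),nosep]
\item It terminates after $O\big((nL)^{14}g^{-20}\log^2(2L/\epsilon)\big)$ calls to {\tt step}.
\item If it accepts, then $\dist(p,\Delta)\le8\epsilon$.
\item Otherwise it outputs a certificate $S$ with $\Delta\subseteq P_S$ and $p\notin P_S$.
\end{enumerate}
\end{thm}
\begin{proof}
Initially $\Phi_0(q)\le2L^2$, so by Lemma~\ref{lem:descent} the first loop makes $O(L^2/\gamma)$ calls. Each ellipsoid update multiplies the volume by at most $e^{-1/(2n+2)}$, so there are $O(n^2\log(2L/\epsilon))$ updates. Lemma~\ref{lem:track} and the bound on $1/\gamma$ now give (a). Statement (c) follows from the two lemmas and Proposition~\ref{prop:cert}.

For (b), suppose $\dist(p,\Delta)>8\epsilon$. Since $\Delta$ is convex, some unit vector $x_*$ satisfies $\ip{x_*}{z-p}\ge8\epsilon$ for all $z\in\Delta$. We also have $\|z-p\|\le2L$ on $\Delta$. Hence the set
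\[
\mathcal X:=\{x':\|x'\|\le1,\ \ip{x'}{z-p}\ge2\epsilon\text{ for all }z\in\Delta\}
\]
contains the ball of radius $\epsilon/L$ centered at $x_*/2$. Every vector $c$ computed by {\tt decide} satisfies $\ip{c}{x'-x}>0$ for all $x'\in\mathcal X$. This is clear if $\|x\|>1$. Otherwise $c=q'-p$ with $q'\in\Delta$, and
\begin{equation}\label{eq:cut}
\ip{x'}{q'-p}\ge2\epsilon>\epsilon\ge\ip{x}{q'-p}.
\end{equation}
Thus $c\neq0$ and $\mathcal X\subseteq\mathcal E$ at every iteration, so the algorithm cannot accept.
\end{proof}

\subsection{Log-domain interpretation}
Suppose all blocks have size one. Then $\fn=0$, the vector $w_a:=|\psi_a|^2$ is a probability distribution with mean $q=\sum_aw_a\omega_a$, and $b$ is the usual vector of reduced costs. Up to normalization, case (i) of Definition~\ref{def:step} is the update
\[
\log w_a\ \leftarrow\ \log w_a+2\log\Big(1-\sigma\frac{b_a}{1+|b_a|}\Big).
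\]
Case (ii) moves mass to coordinates of negative reduced cost that carry almost none. Case (iii) occurs when all reduced costs exceed $-\theta$, which is approximate dual feasibility.

With larger blocks, a negative reduced cost need not be a direction of descent. The mass placed there can create off-diagonal entries in $\mu(\psi)$, which shift its eigenvalues and may cancel the gain. The orthogonality condition in case (ii) selects the directions for which this does not happen.

\subsection{Comparison with scaling algorithms}
A scaling step in the direction $y$ multiplies $\psi_a$ by $e^{-sb_a}$. In {\tt track}, the reduced costs $b_a$ can range from order $1$ to order $1/\epsilon$. A step $s$ that is short enough for the large costs barely changes the coordinates with small costs. The clipped multiplier in \eqref{eq:local} moves both kinds at a useful rate, but it is generally not the action of an element of $G$. The iterates therefore change orbits, and lower bounds on distances within an orbit~\cite{fr} do not apply to them. For the same reason, our method does not compute the moment polytope of a single given orbit closure.

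\section{Spectra and descent}\label{sec:descent}
We first bound the change of $\Phi_x$ under a perturbation of the moment. We then bound the perturbation caused by an update. Both estimates use the following weighted norm on $\fg$:
\[
\|E\|_y^2:=\sum_{i,j}(1+|y_i-y_j|)\,|E_{ij}|^2 .
\]
A pair $(i,j)$ is an \emph{inversion} of $y$ if $(i-j)(y_i-y_j)>0$. We write $E^\circ$ for the matrix obtained from $E$ by setting its entries at inversions to zero.

\subsection{An upper model for the objective}
Entries at inversions can only lower the objective to second order. The next lemma makes this precise, with a constant that does not depend on $x$.

\begin{lem}\label{lem:model}
Let $q\in\R^n$ be nonincreasing in each block, with $\|q\|\le2L$. Suppose that $x=0$ or $\|q-p\|\le g/4$, and let $y:=x+q-p$. Then every Hermitian $E\in\fg$ with $\|E\|\le1/\Lambda$ satisfies
\begin{equation}\label{eq:model}
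\Phi_x\big(\lambda(\diag q+E)\big)\ \le\ \Phi_x(q)+\ip{y}{E}+\Lambda\big(\|E^\circ\|_y^2+\|E\|\,\|E\|_y^2\big).
\end{equation}
\end{lem}
\begin{proof}
Suppose first that $\|q-p\|\le g/4$. Then the gaps of $q$ are at least $g/2$, and $|q_i-q_j|\le2L$. Write $\lambda=\lambda(\diag q+E)$ and $r_i:=\lambda_i-q_i-E_{ii}$. From $\|\lambda\|=\|\diag q+E\|$ we get $\frac12\|\lambda-q\|^2=\frac12\|E\|^2-\ip{q}{r}$. Hence
\[
\Phi_x(\lambda)-\Phi_x(q)=\ip{y}{\lambda-q}+\tfrac12\|\lambda-q\|^2=\ip{y}{E}+\ip{y}{r}+\tfrac12\|E\|^2-\ip{q}{r}.
\]
Apply Lemma~\ref{lem:pert} of the appendix with $z=y$ and with $z=q$. The right side is then at most
\[
\ip{y}{E}+\sum_{i<j}\frac{y_i-y_j}{q_i-q_j}|E_{ij}|^2+\frac12\sum_iE_{ii}^2+\frac{1200\,n(1+2L)}{g^2}\|E\|\,\|E\|_y^2 .
\]
In the first sum, inversions contribute nonpositive terms. The remaining terms of the two sums total at most $\|E^\circ\|_y^2/g$. This proves \eqref{eq:model}.

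Now suppose that $x=0$, so that $y=q-p$ and $\|y\|\le3L$. Here $q$ may have repeated entries, so we rotate $P:=\diag p$ instead. Let $E':=E-E^\circ$, and define a skew-Hermitian $Z\in\fg$ by $Z_{ij}:=E'_{ij}/(p_j-p_i)$ for $i\ne j$ and $Z_{ii}:=0$. Then $[Z,P]=E'$ and $\|Z\|\le\|E\|/g$. Since $e^{sZ}$ is unitary, Taylor's formula gives $e^ZPe^{-Z}=P+E'+T$ with
\[
\|T\|\le\|E\|^2/g,\qquad\big\|T-\tfrac12[Z,E']\big\|\le\|E\|^3/g^2 .
\]
By the definition of an inversion,
\[
\ip{y}{[Z,E']}=\sum_{(i,j)\text{ inversion}}\frac{y_i-y_j}{p_j-p_i}|E_{ij}|^2\ \ge\ 0 .
\]
Lemma~\ref{lem:facts}(d), applied to $\diag q+E$ and $e^ZPe^{-Z}$, now yields
\begin{align*}
\Phi_0(\lambda(\diag q+E))&\le\tfrac12\|\diag y+E^\circ-T\|^2\\
&\le\Phi_0(q)+\ip{y}{E}-\ip{y}{T}+\|E^\circ\|^2+\|T\|^2\\
&\le\Phi_0(q)+\ip{y}{E}+\|E^\circ\|^2+(3L+1)\|E\|^3/g^2,
\end{align*}
which implies \eqref{eq:model}.
\end{proof}

\subsection{Moments along geodesics}
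Fix $q$ with $\|q\|\le2L$ and $y\in\R^n$, and let $b$ be as in \eqref{eq:local}. For $u,v\in\C^N$, define $m(u,v)\in\fg$ by
\[
m(u,v)_{ij}:=\ip{u}{\pi(e_{ji})v}\quad(i\ne j),\qquad m(u,v)_{ii}:=\ip{u}{\pi(e_{ii})v}-q_i\ip{u}{v}.
\]
Then $m(\psi,\psi)=\mu(\psi)-\diag q$ for every unit vector $\psi$. Part (c) below is the source of the uniformity in $y$: each term on its right side contains the large weights only once.

\begin{lem}\label{lem:moment}
The following statements hold for all $u,v\in\C^N$.
\begin{enumerate}[label=(\alph*),nosep]
\item $m(v,u)=m(u,v)^*$ and $\|m(u,v)\|\le A\|u\|\|v\|$.
\item $\ip{y}{m(u,v)}=\sum_ab_a\overline{u_a}v_a$.
\item $\|m(u,v)\|_y\le A\big(\|u\|_b\|v\|+\|u\|\|v\|_b\big)$.
\end{enumerate}
\end{lem}
\begin{proof}
Statements (a) and (b) follow from the definitions, since each entry of $m(u,v)$ has modulus at most $3L\|u\|\|v\|$.

For (c), fix $i\ne j$ and let $h:=|y_i-y_j|$. Let $u'$ and $v'$ be the restrictions of $u$ and $v$ to the coordinates with $|b_a|\ge h/2$. By Lemma~\ref{lem:facts}(b), $\pi(e_{ji})$ only connects coordinates whose reduced costs differ by $h$. Hence $\ip{u-u'}{\pi(e_{ji})(v-v')}=0$, and
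\[
|m(u,v)_{ij}|\le L\big(\|u'\|\|v\|+\|u\|\|v'\|\big).
\]
We have $(1+h)\|u'\|^2\le2\|u\|_b^2$, and likewise for $v'$. So
\[
\sqrt{1+h}\,|m(u,v)_{ij}|\le3L\big(\|u\|_b\|v\|+\|u\|\|v\|_b\big).
\]
The same bound holds on the diagonal, where $h=0$. There are at most $n^2$ entries, which gives (c).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:descent}}
Let $y=x+q-p$, and use the notation of Definition~\ref{def:step}.

In case (iii), $S$ is a certificate by definition. Every $z\in P_S$ satisfies $\ip{y}{z-q}>-\theta$, whereas
\[
\ip{y}{p-q}=-\ip{x}{q-p}-\|q-p\|^2\le-\Phi_x(q)<-\theta .
\]
So $p\notin P_S$.

In the other two cases, $\|\phi\|\le\sigma\le\frac14$, and so $\frac12\le\|\psi+\phi\|^2\le2$. Let $\psi':=(\psi+\phi)/\|\psi+\phi\|$. Then
\begin{equation}\label{eq:E}
\mu(\psi')=\diag q+E+\frac{m(\psi,\psi)}{\|\psi+\phi\|^2},\qquad
E:=\frac{m(\phi,\psi)+m(\psi,\phi)+m(\phi,\phi)}{\|\psi+\phi\|^2}.
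\end{equation}
Since $(\psi,q)$ is aligned, $m(\psi,\psi)=0$ and $q_+=\lambda(\diag q+E)$. By Lemma~\ref{lem:moment}(a), $\|E\|\le6A\sigma\le1/\Lambda$, so Lemma~\ref{lem:model} applies. Write
\[
\kappa:=\|\chi\|_b,\qquad\text{so that}\qquad\kappa^2=\sum_a\frac{b_a^2}{1+|b_a|}|\psi_a|^2 .
\]
The inequality $1+s\le2+2s^2/(1+s)$ for $s\ge0$ gives
\begin{equation}\label{eq:psib}
\|\psi\|_b^2\le2+2\kappa^2 .
\end{equation}

\paragraph{Case (i).} Here $\phi=-\sigma\chi$ and $\kappa>\delta$. By Lemma~\ref{lem:moment}(b),
\[
\|\psi+\phi\|^2\ip{y}{E}=-2\sigma\kappa^2+\sigma^2\sum_ab_a|\chi_a|^2\le-\sigma\kappa^2,
\]
so $\ip{y}{E}\le-\sigma\kappa^2/2$. Since $\|\chi\|\le\min\{1,\kappa\}$, inequality \eqref{eq:psib} implies $\|\chi\|\|\psi\|_b\le2\kappa$. Lemma~\ref{lem:moment}(c) then gives $\|m(\chi,\psi)\|_y\le3A\kappa$ and $\|m(\chi,\chi)\|_y\le2A\kappa$. Hence $\|E\|_y\le16A\sigma\kappa$, and \eqref{eq:model} yields
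\[
\Phi_x(q_+)-\Phi_x(q)\le-\tfrac12\sigma\kappa^2+512\Lambda A^2\sigma^2\kappa^2\le-\tfrac14\sigma\kappa^2\le-\gamma .
\]

\paragraph{Case (ii).} Here $\phi=\sigma u$ and $\kappa\le\delta$, so $\|\psi\|_b\le2$ by \eqref{eq:psib}. Write $\psi=v+w$. Both $u$ and $w$ are supported on the coordinates with $b_a\le-\theta$, where $|b_a|/(1+|b_a|)\ge\theta/2$. Therefore
\[
\|w\|_b\le\frac{2\kappa}{\theta}\le\frac{\sigma\theta}{16},\qquad\sum_ab_a|u_a|^2\le-\frac\theta2\|u\|_b^2\le-\frac\theta4 .
\]
By Lemma~\ref{lem:moment}(b) and the Cauchy--Schwarz inequality,
\[
\|\psi+\phi\|^2\ip{y}{E}\le2\sigma\|u\|_b\|w\|_b-\tfrac14\sigma^2\theta\le-\tfrac18\sigma^2\theta,
\]
so $\ip{y}{E}\le-\sigma^2\theta/16$.

We next show that $m(u,v)^\circ=0$. As $\ip{u}{v}=0$, every entry has the form $m(u,v)_{ij}=\ip{u}{\pi(e_{ji})v}$. If $i<j$, then $e_{ji}\in\fn$, and the entry vanishes by the choice of $u$. If $i\ge j$ and $(i,j)$ is not an inversion, then $y_j\ge y_i$. In that case $\pi(e_{ji})$ does not lower reduced costs, so it maps $V_S$ into $V_S$, and the entry again vanishes.

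It follows that $m(u,\psi)^\circ=m(u,w)^\circ$. The set of inversions is symmetric, so the same holds for the adjoints. Lemma~\ref{lem:moment}(c) gives
\[
\|E^\circ\|_y\le2\big(4A\sigma\|w\|_b+2A\sigma^2\big)\le8A\sigma^2,\qquad
\|E\|_y\le2\big(6A\sigma+2A\sigma^2\big)\le16A\sigma .
\]
Substituting into \eqref{eq:model} and using \eqref{eq:const}, we conclude that
\[
\Phi_x(q_+)-\Phi_x(q)\le-\frac{\sigma^2\theta}{16}+\Lambda\big(64A^2\sigma^4+1536A^3\sigma^3\big)
\le-\frac{\sigma^2\theta}{16}+\frac{1600}{2^{16}}\sigma^2\theta\le-\frac{\sigma^2\theta}{32}\le-\gamma .\qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:track}}
We show that $\Phi_{tx}(q)\le2\theta$ whenever the loop condition is tested. This holds initially, since $t=\theta$, $\Phi_0(q)\le\theta$ and $\|q-p\|\le1$. It is preserved by a doubling, since then $\Phi_{2tx}(q)\le2\Phi_{tx}(q)\le2\theta$.

When {\tt step} is called, we have $\ip{x}{q-p}>0$. Hence $\frac12\|q-p\|^2\le2\theta$, that is, $\|q-p\|\le g/4$. Lemma~\ref{lem:descent} therefore applies, and the call either produces the required certificate or lowers $\Phi_{tx}$ by $\gamma$. This preserves the invariant. It also shows that at most $1+\theta/\gamma$ calls are made for each value of $t$.

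Finally, $t$ is doubled only if $t\epsilon<\Phi_{tx}(q)\le\theta$. So $t\le2\theta/\epsilon$ throughout, and $t$ takes at most $2+\log_2(1/\epsilon)$ values. \qed

\section{Exact membership}\label{sec:exact}
We now pass to the Turing model. The input consists of the matrices $\pi(e_{ij})$, with entries in $\mathbb{Q}(\sqrt{-1})$, the integer $L$, and rational $p$ and $g$. For tensor products and exterior powers, the matrices have entries in $\{0,\pm1\}$.

\begin{thm}\label{thm:exact}
There is a deterministic algorithm that, under Assumption~\ref{ass:gap}, decides whether $p\in\Delta$ in time polynomial in the input length, $L$ and $1/g$. If $p\notin\Delta$, it also outputs a certificate $S$ with $p\notin P_S$.
\end{thm}
\noindent The proof has two parts: {\tt decide} can be run with rounded numbers, and an accuracy of polynomial bit length determines the exact answer.

\subsection{Finite precision}
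\begin{prop}\label{prop:round}
For rational $\epsilon$, the procedure {\tt decide} can be implemented in time polynomial in the input length, $L$, $1/g$ and the bit length of $\epsilon$, with the guarantees (b) and (c) of Theorem~\ref{thm:main}.
\end{prop}
\begin{proof}
Let $\zeta:=\gamma\epsilon/(24L)$. We replace {\tt align}$(\psi')$ by a routine that returns a unit vector $\psi_+$ over $\mathbb{Q}(\sqrt{-1})$ and a sorted rational vector $q_+$ satisfying
\[
\|\mu(\psi_+)-\diag q_+\|\le\zeta,\qquad\|q_+-\lambda(\mu(\psi'))\|\le\zeta .
\]
Jacobi's method~\cite{gvl} provides such a routine. It diagonalizes and sorts $\mu(\psi')$ to the required accuracy with $O(n^2\log(nL/\zeta))$ plane rotations $e^Z$, each with $\|Z\|=O(1)$. We apply each rotation to the vector by summing the power series of $e^{\pi(Z)}$. These maps are unitary, so rounding errors only add up. At the end we round to a rational point of the sphere by stereographic projection. The bit length of the result is polynomial in $\log(NnL/\zeta)$, so it does not grow from one call to the next.

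The rest of {\tt step} is done in exact rational arithmetic. In particular, the rank test in Definition~\ref{def:step} is exact, and any certificate is valid.

The proof of Lemma~\ref{lem:descent} used exact alignment only to discard the last term in the expression \eqref{eq:E} for $\mu(\psi')$. That term now has norm at most $2\zeta$. Thus $\Phi_{tx}(\lambda(\diag q+E))\le\Phi_{tx}(q)-\gamma$ still holds, and $\|q_+-\lambda(\diag q+E)\|\le3\zeta$ by Lemma~\ref{lem:facts}(d). Since $\|tx\|\le1/\epsilon$, the function $\Phi_{tx}$ is $(4L/\epsilon)$-Lipschitz on the ball of radius $2L$. Each call therefore still gains $\gamma/2$. The same is true of $\Phi_0$ in the first loop, and the iteration bounds change by a constant factor.

A point returned by {\tt track} is within $\zeta<\epsilon$ of $\Delta$. Hence \eqref{eq:cut} holds with $2\epsilon-\zeta$ in place of $2\epsilon$, and the cuts remain valid. For the outer loop, we use the finite-precision central-cut ellipsoid method~\cite[Theorem 3.2.1]{gls}. With polynomially many cuts and bits, it encloses $\mathcal X$ in an ellipsoid of any prescribed volume.
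\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}
Let $\ell$ be a common denominator of the entries of $p$, and let $\epsilon_0:=1/(\ell(2L)^n)$. We claim that $p\notin\Delta$ implies $\dist(p,\Delta)\ge\epsilon_0$.

Indeed, Theorem~\ref{thm:main}, applied with a sufficiently small $\epsilon$, gives a set $S$ with $\Delta\subseteq P_S$ and $p\notin P_S$. The polytope $P_S$ has integer vertices of norm at most $L$. It is therefore defined by inequalities $\ip{h}{z}\ge\beta$ in which $\beta$ is an integer and $h$ is the generalized cross product of $n-1$ vectors, each a difference of vertices or a standard basis vector. So $h$ is integral, and $\|h\|\le(2L)^{n-1}$ by Hadamard's inequality. The point $p$ violates one of these inequalities, necessarily by at least $1/\ell$. This proves the claim.

Now run the algorithm of Proposition~\ref{prop:round} with $\epsilon=\epsilon_0/16$. If it accepts, then $\dist(p,\Delta)<\epsilon_0$, and so $p\in\Delta$. Otherwise it outputs the required certificate. \qed

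\subsection{Linear optimization and Kronecker coefficients}
Let $\Delta_g$ denote the set of points of $\Delta$ that satisfy Assumption~\ref{ass:gap}.

\begin{cor}
A rational linear function can be minimized exactly over $\Delta_g$, or $\Delta_g$ found to be empty, in deterministic time polynomial in the input length, $L$ and $1/g$.
\end{cor}
\begin{proof}
Consider the polytope defined by the gap inequalities and by $P_S$ for all certificates $S$. By Theorem~\ref{thm:exact}, it has the same rational points as $\Delta_g$. Both polytopes are rational, so they are equal. Hence $\Delta_g$ is defined by inequalities of polynomial bit length. Theorem~\ref{thm:exact}, followed by a linear program over $P_S$, gives a separation oracle for it. For such polyhedra, separation implies optimization in polynomial time~\cite[Theorem 6.4.9]{gls}.
\end{proof}

Let $\alpha_1,\alpha_2,\alpha_3$ be partitions of an integer $k$ with $n_1,n_2,n_3$ nonzero parts. The point $(\alpha_1,\alpha_2,\alpha_3)/k$ lies in the Kronecker polytope if and only if the Kronecker coefficient of $(s\alpha_1,s\alpha_2,s\alpha_3)$ is positive for some integer $s\ge1$~\cite{klyachko,chm}. Deciding positivity for $s=1$ is $\mathsf{NP}$-hard~\cite{imw}. Theorem~\ref{thm:exact}, with $N=n_1n_2n_3$ and $L=2$, gives the following.

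\begin{cor}
Suppose that consecutive parts of each $\alpha_i$ differ by at least $gk$. Then one can decide whether some multiple of $(\alpha_1,\alpha_2,\alpha_3)$ has a positive Kronecker coefficient in deterministic time polynomial in $n_1,n_2,n_3$, $\log k$ and $1/g$.
\end{cor}

\subsection{Repeated eigenvalues}
Without Assumption~\ref{ass:gap}, we obtain only a deterministic counterpart of the low-accuracy guarantee in~\cite{bfgoww18}.

\begin{prop}
Let $p$ be rational and nonincreasing in each block, and let $\eta\in(0,1)$ be rational. In deterministic time polynomial in the input length, $L$ and $1/\eta$, one can find either a unit vector $\psi$ with $\|\lambda(\mu(\psi))-p\|\le\eta$ or a certificate $S$ with $p\notin P_S$.
\end{prop}
\begin{proof}
Let $g:=\eta/(4n^2)$ and $p'_i:=p_i-gi$. Then $p'$ satisfies Assumption~\ref{ass:gap} and $\|p'-p\|\le\eta/4$. Replace $L$ by $L+1$. Run the first loop of {\tt decide} for $p'$, rounding as in Proposition~\ref{prop:round}, and stop once $\|q-p'\|\le\eta/2$. If this happens, the current $\psi$ is as required.

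Otherwise {\tt step} outputs a certificate $S$ at a point where $y=q-p'$ has norm greater than $\eta/2$. Every $z\in P_S$ then satisfies $\ip{y}{z-p'}>\|y\|^2-\theta$. Hence $\|z-p'\|>\eta/2-2\theta/\eta>\eta/4$, and so $p\notin P_S$.
\end{proof}

We have not shown that membership is in $\mathsf{P}$ for all inputs. Near a repeated eigenvalue, the coefficients $(y_i-y_j)/(q_i-q_j)$ in the proof of Lemma~\ref{lem:model} are no longer controlled by the local norm, and our steps become too short. Spectra with repeated or exponentially close nonzero eigenvalues, such as uniform marginals, therefore remain open at high accuracy. Also, when $p\in\Delta$, our algorithm concludes this from convexity and does not construct a state whose spectra are exponentially close to $p$. Finally, the exponents in Theorem~\ref{thm:main} are far too large for practical use, and we report no experiments.

{\small
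\begin{thebibliography}{99}
\bibitem{ak} M. Altunbulak and A. Klyachko. The Pauli principle revisited. \emph{Comm. Math. Phys.}, 282, 2008.
\bibitem{bhatia} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{bcmw} P. B\"urgisser, M. Christandl, K. Mulmuley, and M. Walter. Membership in moment polytopes is in NP and coNP. \emph{SIAM J. Comput.}, 46, 2017.
\bibitem{bfgoww18} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter, and A. Wigderson. Efficient algorithms for tensor scaling, quantum marginals, and moment polytopes. \emph{FOCS}, 2018.
\bibitem{bfgoww19} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter, and A. Wigderson. Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. \emph{FOCS}, 2019.
\bibitem{chm} M. Christandl, A. Harrow, and G. Mitchison. Nonzero Kronecker coefficients and what they tell us about spectra. \emph{Comm. Math. Phys.}, 270, 2007.
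\bibitem{cb} C. Criscitiello and N. Boumal. Negative curvature obstructs acceleration for strongly geodesically convex optimization, even with exact first-order oracles. \emph{COLT}, 2022.
\bibitem{cnw} C. Criscitiello, H. Nieuwboer, and M. Walter. Negative curvature obstructs the existence of good barriers for interior-point methods. arXiv:2604.07319, 2026.
\bibitem{dikin} I. I. Dikin. Iterative solution of problems of linear and quadratic programming. \emph{Soviet Math. Dokl.}, 8, 1967.
\bibitem{dsw} M. L. Do\u{g}an, K. Sakabe, and M. Walter. Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters. arXiv:2609.06633, 2026.
\bibitem{fr} C. Franks and P. Reichenbach. Barriers for recent methods in geodesic optimization. \emph{CCC}, 2021.
\bibitem{franz} M. Franz. Moment polytopes of projective $G$-varieties and tensor products of symmetric group representations. \emph{J. Lie Theory}, 12, 2002.
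\bibitem{gvl} G. Golub and C. Van Loan. \emph{Matrix Computations}. Johns Hopkins University Press, 4th edition, 2013.
\bibitem{gls} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{hz} J. Hersch and B. Zwahlen. \'Evaluations par d\'efaut pour une somme quelconque de valeurs propres d'un op\'erateur $C=A+B$ \`a l'aide de valeurs propres de $A$ et de $B$. \emph{C. R. Acad. Sci. Paris}, 254, 1962.
\bibitem{hnw} H. Hirai, H. Nieuwboer, and M. Walter. Interior-point methods on manifolds: theory and applications. \emph{FOCS}, 2023. arXiv:2303.04771.
\bibitem{imw} C. Ikenmeyer, K. Mulmuley, and M. Walter. On vanishing of Kronecker coefficients. \emph{Comput. Complexity}, 26, 2017.
\bibitem{kato} T. Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.
\bibitem{kirwan} F. Kirwan. \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}. Princeton University Press, 1984.
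\bibitem{kirwanIII} F. Kirwan. Convexity properties of the moment mapping, III. \emph{Invent. Math.}, 77, 1984.
\bibitem{klyachko} A. Klyachko. Quantum marginal problem and representations of the symmetric group. arXiv:quant-ph/0409113, 2004.
\bibitem{kt} A. Knutson and T. Tao. The honeycomb model of $GL_n(\C)$ tensor products I: proof of the saturation conjecture. \emph{J. Amer. Math. Soc.}, 12, 1999.
\bibitem{ness} L. Ness, with an appendix by D. Mumford. A stratification of the null cone via the moment map. \emph{Amer. J. Math.}, 106, 1984.
\bibitem{permenter} F. Permenter. A geodesic interior-point method for linear optimization over symmetric cones. arXiv:2008.08047, 2020.
\bibitem{ressayre} N. Ressayre. Geometric invariant theory and the generalized eigenvalue problem. \emph{Invent. Math.}, 180, 2010.
\bibitem{vw} M. Vergne and M. Walter. Inequalities for moment cones of finite-dimensional representations. \emph{J. Symplectic Geom.}, 15, 2017.
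\bibitem{vwquiver} M. Vergne and M. Walter. Moment cone membership for quivers in strongly polynomial time. Preprint, 2023.
\bibitem{ye} Y. Ye. On the complexity of approximating a KKT point of quadratic programming. \emph{Math. Program.}, 80, 1998.
\bibitem{ellsym} A polynomial linearly-convergent ellipsoid search algorithm for Riemannian optimization on locally symmetric manifolds. arXiv:2612.25727, 2026.
\end{thebibliography}}

\appendix
\section{Appendix}
We prove the perturbation bound used in Lemma~\ref{lem:model}. The second-order term is classical~\cite{kato}. What we need in addition is that the error involves $z$ only through the weights $|z_i-z_j|$.

\begin{lem}\label{lem:pert}
Let $q\in\R^n$ satisfy $q_i-q_{i+1}\ge g/2$ within each block, and let $E\in\fg$ be Hermitian with $\|E\|\le g/40$. Define $r_i:=\lambda_i(\diag q+E)-q_i-E_{ii}$. Then, for every $z\in\R^n$,
\[
\Big|\ip{z}{r}-\sum_{i<j}\frac{z_i-z_j}{q_i-q_j}|E_{ij}|^2\Big|\ \le\ \frac{1200\,n}{g^2}\,\|E\|\sum_{i,j}|z_i-z_j|\,|E_{ij}|^2 .
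\]
\end{lem}
\begin{proof}
It suffices to treat one block and add the results. Fix a set $I$ of indices. Write $E=E_0+E_1$, where $E_1$ consists of the entries with exactly one index in $I$. Let $\rho:=g/10$, and consider complex $(s,t)$ with $|s|\|E_0\|\le\rho$ and $|t|\|E_1\|\le\rho$. The discs of radius $2\rho$ about the points $q_i$ are disjoint. By the Bauer--Fike theorem and continuity, each contains exactly one eigenvalue $\lambda_i(s,t)$ of $\diag q+sE_0+tE_1$, and this eigenvalue is holomorphic in $(s,t)$. Define
\[
f(s,t):=\sum_{i\in I}\big(\lambda_i(s,t)-q_i-sE_{ii}\big),\qquad\text{so that}\qquad|f|\le3n\rho,\quad f(1,1)=\sum_{i\in I}r_i .
\]
At $t=0$ the matrix is block diagonal with respect to $I$, so $f(s,0)=0$. Changing the sign of the coordinates in $I$ shows that $f$ is even in $t$. Hence $f=\sum_{k\ge0,\,l\ge2}c_{kl}s^kt^l$. Second-order perturbation theory and Cauchy's estimates give
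\[
c_{02}=\sum_{i\in I,\,j\notin I}\frac{|E_{ij}|^2}{q_i-q_j},\qquad
|c_{kl}|\le3n\rho\Big(\frac{\|E_0\|}{\rho}\Big)^k\Big(\frac{\|E_1\|}{\rho}\Big)^l .
\]
Let $\tau:=\|E\|/\rho\le\frac14$. Since $(1-\tau)^{-2}-1\le4\tau$, summing the other coefficients yields
\begin{equation}\label{eq:subset}
\Big|\sum_{i\in I}r_i-\sum_{i\in I,\,j\notin I}\frac{|E_{ij}|^2}{q_i-q_j}\Big|\le3n\rho\,\frac{\|E_1\|^2}{\rho^2}\,4\tau=\frac{1200\,n}{g^2}\|E\|\,\|E_1\|^2 .
\end{equation}

Now take $I=I_\beta:=\{i:z_i>\beta\}$ and integrate \eqref{eq:subset} over $\beta\in\R$. Since $\sum_ir_i=0$, the first sum integrates to $\ip{z}{r}$. The set of $\beta$ with $i\in I_\beta$ and $j\notin I_\beta$ has measure $\max\{z_i-z_j,0\}$. So the second sum integrates to $\sum_{i<j}\frac{z_i-z_j}{q_i-q_j}|E_{ij}|^2$, and $\|E_1\|^2$ integrates to $\sum_{i,j}|z_i-z_j||E_{ij}|^2$.
\end{proof}

\end{document}
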